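\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\SV}{SV}

\begin{document}

\title[Scalar curvature and spherical volume]{Scalar Curvature, Sharp Spherical Volume Bound and Geometric Rigidity}
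\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Besson--Courtois--Gallot upper bound for the spherical volume holds, with its sharp constant, under a lower bound for the scalar curvature alone. Let $(M^n,g)$ be closed, with $3\leq n\leq5$, residually finite fundamental group and $\Sc_g\geq-n(n-1)$. Then the spherical volume of $M$, stabilized over finite covers, is at most $\bigl((n-1)^2/4n\bigr)^{n/2}\Vol(M,g)$, with equality exactly when $g$ is hyperbolic. No spin or Novikov assumption is needed. We deduce a sharp bound for the Yamabe invariant and explicit constants in Gromov's simplicial volume inequality.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with universal cover $(\widetilde M,\widetilde g)$. The \emph{spherical volume} of Besson, Courtois and Gallot (see \cite{BCG91,BCG95,Song}) is
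\[
 \SV(M):=\inf_\Phi\int_M\Jac\Phi\,dv_g,
\]
where $\Phi$ runs over the $\pi_1(M)$-equivariant Lipschitz maps from $\widetilde M$ to the unit sphere of $L^2(\widetilde M)$, and $\Jac$ is the $n$-dimensional Jacobian. It does not depend on $g$. We use its stable form
\[
 \SV_\infty(M):=\inf\left\{\frac{\SV(M')}{D}: M'\to M\text{ a connected cover of finite degree }D\right\}.
\]

This invariant is the volume counterpart of the bottom of the spectrum $\lambda_1(\widetilde M,\widetilde g)$, which is a lower bound for the mean energy of the same maps $\Phi$. Both are controlled by the volume entropy:
\begin{equation}\label{eq:entropy}
 \lambda_1(\widetilde M,\widetilde g)\leq\frac{\Ent(g)^2}{4},
 \qquad
 \SV(M)\leq\left(\frac{\Ent(g)^2}{4n}\right)^{n/2}\Vol(M,g).
\end{equation}
If $\Ric_g\geq-(n-1)g$, then $\Ent(g)\leq n-1$. Thus \eqref{eq:entropy} gives Cheng's estimate \cite{Cheng} and the Besson--Courtois--Gallot form of Gromov's main inequality \cite{Gromov82}. Both are equalities for hyperbolic metrics; for the spherical volume this is the central result of \cite{BCG95}.

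Agol, Storm and Thurston \cite{AST} conjectured that, in dimension three, the entropy bound persists under the assumption $\Sc_g\geq-6$. Kazaras, Song and Xu \cite{KSX} showed that it does not. One may still ask whether its two consequences persist. For the bottom spectrum the answer is positive. After work of Davaux \cite{Davaux} and Munteanu--Wang \cite{MW}, the following was obtained by higher index theory.

\begin{theorem}[Wang--Zhu, see \cite{WZ24,WZ26}]
Let $(M^n,g)$ be closed and rationally essential, with spin universal cover, and suppose that the Strong Novikov Conjecture holds for $\pi_1(M)$. If $\Sc_g\geq-n(n-1)$, then $\lambda_1(\widetilde M,\widetilde g)\leq(n-1)^2/4$, and equality holds only if $g$ is hyperbolic.
\end{theorem}

Less is known about the volume inequality. Gromov \cite{Gromov86} conjectured its non-sharp consequence $\|M\|\leq C_n\Vol(M,g)$ for the simplicial volume. The vanishing case for spin universal covers is due to Ma--Wang--Xie--Yu--Zhu \cite{MWXYZ}, and the case of K\"ahler surfaces to Min--Zheng--Zhu \cite{MZZ}. The preprint \cite{OAI1} proves the conjecture in all dimensions, with an unspecified constant. The sharp inequality for the spherical volume holds in dimension three, by Perelman's work and the computation in \cite{Song}.

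In this paper, we prove the sharp inequality and its rigidity in dimensions four and five. The proof also covers dimension three, without Ricci flow.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a closed connected Riemannian manifold with $\Sc_g\geq-n(n-1)$. Suppose that
\begin{itemize}
\item $3\leq n\leq5$,
\item $\pi_1(M)$ is residually finite.
\end{itemize}
Then
\[
 \SV_\infty(M)\leq\left(\frac{(n-1)^2}{4n}\right)^{n/2}\Vol(M,g),
\]
and equality holds if and only if $(M,g)$ is hyperbolic.
\end{theorem}

No reference metric on $M$ is assumed, and the hypothesis on $\pi_1(M)$ holds whenever this group is linear. If $M$ happens to be hyperbolic, the inequality becomes the volume comparison conjectured by Schoen \cite{Schoen}. The scale invariant form of the theorem is a sharp bound for the Yamabe invariant $\sigma(M)$ by a homotopy invariant.

\begin{corollary}[Yamabe invariant]\label{cor:yamabe}
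Let $M$ be as in Theorem~\ref{thm:main}. Every metric $g$ on $M$ satisfies
\[
 \int_M(\Sc_g)_-^{n/2}\,dv_g\geq\left(\frac{4n^2}{n-1}\right)^{n/2}\SV_\infty(M).
\]
In particular, if $\SV_\infty(M)>0$, then $\sigma(M)\leq-\frac{4n^2}{n-1}\SV_\infty(M)^{2/n}$.
\end{corollary}

We also obtain Gromov's inequality with an explicit constant.

\begin{corollary}[Simplicial volume]\label{cor:simplicial}
Let $(M,g)$ be as in Theorem~\ref{thm:main} and oriented. Then
\[
 \|M\|\leq\sqrt{n!}\;\frac{(n-1)^n}{n^{n/2}}\Vol(M,g).
\]
The constant is less than $25$ for $n=4$ and less than $201$ for $n=5$.
\end{corollary}

We do not prove Theorem~\ref{thm:main} for $n\geq6$ or for arbitrary groups. The dimension is used in an essential way in Lemma~\ref{lem:algebra}(3), and residual finiteness is used in Section~\ref{sec:proof}.

\subsection*{Main difficulties}

To bound $\lambda_1$, one test function suffices, and it may live on a small part of $M$. To bound $\SV$, we need a whole partition of unity of test functions, and the resulting map must be controlled at every point. We therefore abandon the given metric. We nearly minimize a weighted volume among all larger metrics. Whenever the gradient estimate of Yau \cite{Yau} and Li--Wang \cite{LiWang} fails for a function, stretching the metric along that function decreases the weighted volume. Hence minimizing sequences obey the sharp gradient estimate on average, although we never bound their Ricci curvature.

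This controls the map on most of the weighted volume. What remains is a region of large weighted scalar curvature, whose Riemannian volume is not controlled at all. Theorem~\ref{thm:jacobian} removes it. We replace the map by a nearby minimizer of a regularization of the sum of the singular values of its differential. The logarithm of the Jacobian then satisfies a differential inequality in which only the scalar curvature appears to leading order.

Graph deformations go back to Schoen--Yau \cite{SY}. From \cite{OAI1} we take the idea of applying them to one coordinate of a probability map at a time, while a weighted measure is kept fixed. A deformation which changes its form at a prescribed slope appears in \cite{OAI2}. Our weighted volume is equivalent to the expander entropy of Feldman--Ilmanen--Ni \cite{FIN}. The maximum principle for the volume element of a graph is familiar from minimal graphs (see \cite{MTWang}). We do not use the main theorems of \cite{OAI1,OAI2}.

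\subsection*{Organization of the paper}
Section~\ref{sec:ingredients} collects formulas for the weighted scalar curvature. Section~\ref{sec:jacobian} proves the pointwise Jacobian bound, and Section~\ref{sec:gradient} proves the gradient estimates along minimizing sequences. These two sections are independent. We combine them in Section~\ref{sec:proof}.

\section{Some analytic ingredients}\label{sec:ingredients}

All manifolds are closed and connected, $3\leq n\leq5$, and $\kappa:=n-1$. Given a metric $g$ and a smooth positive measure $\mu=e^{-\phi}dv_g$, we write $\divv$ and $\Delta$ for the $\mu$-weighted operators, and $\divv_g$ and $\Delta_g$ for the Riemannian ones. Indices are raised with $g$. Perelman's weighted scalar curvature \cite{Perelman} is
\[
 S(g,\mu):=\Sc_g+2\Delta_g\phi-|\nabla\phi|^2.
\]
For a positive function $v$ it satisfies
\begin{equation}\label{eq:weight}
 S(g,v^2\mu)=S(g,\mu)-4v^{-1}\Delta v.
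\end{equation}
For a symmetric $2$-tensor $b$, set
\[
 \cB(b):=\divv\divv b-\langle\Ric_g+\nabla^2\phi,b\rangle.
\]
Direct computation and the weighted Bochner formula give, for a vector field $X$ and functions $\psi,\ell$,
\begin{align}
 \cB(\psi g)&=\Delta\psi-\langle\nabla\psi,\nabla\phi\rangle-\psi S(g,\mu),\label{eq:B0}\\
 \cB(X\otimes X)&=(\divv X)^2+2X(\divv X)+\tr(\nabla X)^2,\label{eq:B1}\\
 \cB(\psi\,d\ell\otimes d\ell)&=\divv\bigl(\divv(\psi\nabla\ell)\nabla\ell\bigr)+\psi|\nabla^2\ell|^2\label{eq:B2}\\
 &\qquad+\tfrac12\langle\nabla\psi,\nabla|\nabla\ell|^2\rangle+\psi\langle\nabla\ell,\nabla\Delta\ell\rangle.\notag
\end{align}
Here $\tr(\nabla X)^2=\nabla_iX_j\nabla_jX_i$.

The first ingredient describes the effect of enlarging $g$ while $\mu$ is fixed.

\begin{proposition}\label{prop:stretch}
Let $(g')^{-1}=g^{-1}-b$.
\begin{enumerate}
\item If $0\leq b\leq\frac12g$, then $|S(g',\mu)-S(g,\mu)-\cB(b)|\leq C_n|\nabla b|^2$.
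\item If $g'=g+df\otimes df$, that is, $b=X\otimes X$ with $X=\nabla f/\sqrt{1+|\nabla f|^2}$, then $S(g',\mu)-S(g,\mu)\geq2X(\divv X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a $g'$-orthonormal frame with $[e_i,e_j]=\sum c_{ijk}e_k$, the moving frame formula for the scalar curvature reads
\[
 S(g',\mu)=-\sum\bigl(2e_i(\divv e_i)+(\divv e_i)^2\bigr)-\tfrac14\sum c_{ijk}^2-\tfrac12\sum c_{ijk}c_{ikj}.
\]
Take $e_i=(1-b)^{1/2}E_i$, where $E_i$ is $g$-orthonormal with $\nabla E_i=0$ at a given point. By \eqref{eq:B1}, $S(g',\mu)=-\cB(g-b)+O(|\nabla b|^2)$ at that point. Now (1) follows from \eqref{eq:B0}. Part (2) follows by dropping squares from the weighted Schoen--Yau identity (see \cite[Section~3.1]{OAI1})
\[
 S(g',\mu)-S(g,\mu)=(\divv X)^2+2X(\divv X)+|\II|^2+|d\log W|_{g'}^2,
\]
where $\II$ is the second fundamental form of the graph and $W=\sqrt{1+|\nabla f|^2}$.
\end{proof}

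The second ingredient is the usual conformal reduction. Set
\[
 \cV(M):=\inf\{\Vol(M,g):\Sc_g\geq-n\kappa\}.
\]

\begin{proposition}\label{prop:yamabe}
For every $(g,\mu)$, one has $\cV(M)\leq\int_M\bigl(S(g,\mu)_-/n\kappa\bigr)^{n/2}dv_g$.
\end{proposition}

\begin{proof}
By \eqref{eq:weight}, the operator $-4\Delta_g+\Sc_g-S(g,\mu)$ annihilates $e^{-\phi/2}$, so it is nonnegative. Since $4\leq4(n-1)/(n-2)$, H\"older's inequality shows that the Yamabe constant $Y$ of $[g]$ is at least $-\|S(g,\mu)_-\|_{n/2}$. If $Y<0$, the Yamabe metric with scalar curvature $-n\kappa$ has volume $(|Y|/n\kappa)^{n/2}$ (see \cite{Schoen}). If $Y\geq0$, then $M$ has a metric with $\Sc\geq0$, and $\cV(M)=0$ by scaling.
\end{proof}

The last ingredient is the weighted volume. The equation
\[
 -4\Delta_gv+(\Sc_g+n\kappa)v+4\kappa v\log v=0
\]
has constant sub- and supersolutions, and hence a positive solution, which is unique by the maximum principle. Thus there is a unique measure $\mu_g=v^2dv_g=e^{-\phi}dv_g$ with
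\begin{equation}\label{eq:optimal}
 S(g,\mu_g)=2\kappa\phi-n\kappa.
\end{equation}
Put $J(g):=\mu_g(M)$. If $\Sc_g\geq-n\kappa$, then $v\leq1$, so $J(g)\leq\Vol(M,g)$.

\begin{proposition}\label{prop:comparison}
Let $g,g'$ be metrics, $\mu=\mu_g$ and $\mu_{g'}=v^2\mu$. Suppose that
\begin{equation}\label{eq:gain}
 S(g',\mu)-S(g,\mu)-2\kappa\log\frac{dv_{g'}}{dv_g}\geq G+\divv Z+|Z|^2_{g'}
\end{equation}
for a bounded measurable function $G$ and a smooth vector field $Z$. Then
\[
 \int_M\bigl(Gv^2+|dv|_{g'}^2+(v-1)^2\bigr)d\mu\leq2\kappa\bigl(J(g)-J(g')\bigr).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:weight} and \eqref{eq:optimal}, the left side of \eqref{eq:gain} equals $4v^{-1}\Delta'v-2\kappa\log v^2$, where $\Delta'$ is the Laplacian of $(g',\mu)$. Multiplying by $v^2$ and integrating, we get
\[
 \int_M\bigl(Gv^2-2vZ(v)+|Z|_{g'}^2v^2+4|dv|_{g'}^2+2\kappa v^2\log v^2\bigr)d\mu\leq0.
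\]
Complete the square in $Z$, and use $v^2\log v^2\geq(v^2-1)+(v-1)^2$.
\end{proof}

\section{A pointwise bound for the Jacobian}\label{sec:jacobian}

In this section $(M,g,\mu)$ is fixed and $S=S(g,\mu)$. Differentials are measured in the Hilbert--Schmidt norm, so that $\Jac\Phi\leq(|d\Phi|/\sqrt n)^n$.

\begin{theorem}\label{thm:jacobian}
For every $r_0>0$ there is a continuous nondecreasing function $E$ on $[0,\infty)$, depending only on $n$ and $r_0$, with the following property. Let $\Phi\colon M\to\R^N$ be smooth, let $\Lambda>0$, and let $\Theta$ be a smooth function with
\begin{equation}\label{eq:Theta}
 \Theta>\left(\frac{|d\Phi|}{\sqrt n}+\frac{E(|d\Phi|)-S}{2n\Lambda}\right)_+.
\end{equation}
Then there is a smooth map $F\colon M\to\R^N$ with $|F-\Phi|<r_0$ and $\Jac F<\Theta^n$.
\end{theorem}

\subsection{An identity for the volume element of a graph}

We may assume $N\geq n$. Let $u\colon M\to\R^N$ be smooth, with covariant derivatives $u_i,u_{ij}$ in an orthonormal frame, and let $P=du$. Set
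\[
 a=(1+P^{\mathsf T}P)^{-1},\qquad w=-\tfrac12\log\det a,\qquad X=Pa^{1/2}.
\]
We regard $X$ as a list of $N$ vector fields $X^k$. Then $\sum X^k\otimes X^k=g-a$ and $|X|\leq\sqrt n$. Summing over repeated indices, put
\begin{gather*}
 \Pi=(1+PP^{\mathsf T})^{-1},\qquad Y^i=a^{ik}u_k,\qquad\Gamma^i_{jk}=Y^i\cdot u_{jk},\qquad U=a^{jk}u_{jk},\\
 H=\Pi^{1/2}U,\qquad|\II|^2=a^{ik}a^{jl}\,u_{ij}\cdot\Pi u_{kl},\\
 \cP=\sum\nolimits_k\tr(\nabla X^k)^2+|\II|^2+a^{kl}\Gamma^i_{jk}\Gamma^j_{il}.
\end{gather*}
Thus $|H|$ and $|\II|$ are the lengths of the mean curvature vector and the second fundamental form of the graph of $u$.

\begin{lemma}\label{lem:identity}
One has $|\divv_ga|\leq|a\nabla w|+|H|$ and
\begin{equation}\label{eq:identity}
\begin{split}
 2\divv_g(a\nabla w)+a(\nabla w,\nabla w)={}&S+|\divv X|^2+2\langle X,\nabla\divv X\rangle+\cP-|H|^2\\
 &+O\bigl(\tr a+|a\nabla w|+|H|\bigr),
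\end{split}
\end{equation}
where the implied constant depends only on $(g,\mu)$.
\end{lemma}

\begin{proof}
Differentiation gives
\[
 \nabla_iw=\Gamma^j_{ij},\qquad
 \nabla_ia^{jk}=-a^{jl}\Gamma^k_{il}-a^{kl}\Gamma^j_{il},\qquad
 \nabla_iY^j=a^{jl}\Pi u_{il}-\Gamma^j_{il}Y^l.
\]
Hence $-\nabla_ia^{ik}=Y^k\cdot U+(a\nabla w)^k$. The vector $Y\cdot U$ equals $X^{\mathsf T}H$, which proves the first assertion. Moreover,
\[
 -\divv_g\divv_ga-2\divv_g(a\nabla w)=\nabla_i\bigl[(Y^ia^{jk}-Y^ja^{ik})\cdot u_{jk}\bigr].
\]
The coefficient on the right is skew in $i,j$. So the third derivatives of $u$ contribute a curvature term, which is $O(\tr a)$ because $Y^i\cdot u_l=\delta_{il}-a^{il}$. The four other terms are
\begin{align*}
 (\nabla_iY^i)\cdot U&=|H|^2-(Y^l\cdot U)\nabla_lw,\\
 (Y^i\cdot u_{jk})\nabla_ia^{jk}&=-2a^{kl}\Gamma^i_{jk}\Gamma^j_{il},\\
 -a^{ik}u_{jk}\cdot\nabla_iY^j&=-|\II|^2+a^{kl}\Gamma^i_{jk}\Gamma^j_{il},\\
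 -(Y^j\cdot u_{jk})\nabla_ia^{ik}&=(Y^k\cdot U)\nabla_kw+a(\nabla w,\nabla w).
\end{align*}
On the other hand, $\cB(a)=\divv_g\divv_ga+O(\tr a+|\divv_ga|)$, while \eqref{eq:B0} and \eqref{eq:B1} give
\[
 -\cB(a)=S+|\divv X|^2+2\langle X,\nabla\divv X\rangle+\sum\nolimits_k\tr(\nabla X^k)^2.
\]
Combining these identities proves \eqref{eq:identity}.
\end{proof}

The next lemma is algebraic.

\begin{lemma}\label{lem:algebra}
At every point,
\begin{enumerate}
\item $\cP\geq|\II|^2$;
\item $|H|^2\leq(\tr a)\cP$;
\item $|H-\frac25\divv_gX|^2\leq0.19\,n\cP$. In particular, since $n\leq5$,
\[
 |H|^2\leq0.96\,\cP+C|\divv_gX|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose orthonormal bases in which $P$ is diagonal, with singular values $\lambda_i$, and put $\lambda_k=0$ for $k>n$. Set
\[
 c_i=(1+\lambda_i^2)^{-1/2},\qquad s_i=\lambda_ic_i,\qquad D_{jk}=c_j^{-1}+c_k^{-1}.
\]
There is no summation convention in this proof. Differentiating $X=Pa^{1/2}$ gives
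\begin{equation}\label{eq:dX}
 \nabla_iX^k_j=\frac{(1+c_jc_k)u^k_{ij}-s_js_ku^j_{ik}}{D_{jk}},
\end{equation}
where the second term is absent for $k>n$. We also have
\[
 \Gamma^k_{ij}=s_kc_ku^k_{ij},\qquad|\II|^2=\sum_{i,j,k}(c_ic_jc_ku^k_{ij})^2,\qquad H^k=c_k\sum_ic_i^2u^k_{ii}.
\]
The quadratic forms $\cP$ and $|\II|^2$ therefore split into blocks.

\smallskip
\emph{Distinct indices.} If $k>n$ and $i\neq j$, the contribution of $u^k_{ij}$ to $\cP-|\II|^2$ is a positive multiple of $(u^k_{ij})^2$. For three distinct indices at most $n$, say $1,2,3$, put $x_1=u^1_{23}$, $x_2=u^2_{31}$, $x_3=u^3_{12}$. Multiplied by $\frac12D_{12}D_{23}D_{31}$, the corresponding block of $\cP-|\II|^2$ has diagonal terms $D_{23}(1+c_1c_2)(1+c_1c_3)x_1^2$. The coefficient of $x_1x_2$ is $s_1s_2$ times
\[
 -D_{23}(1+c_1c_3)-D_{13}(1+c_2c_3)+D_{12}s_3^2+\frac{(c_1+c_2)(c_2+c_3)(c_3+c_1)}{c_1c_2}=-\frac{2s_3^2}{c_3}.
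\]
The multiplied block is thus at least $\sum_{\mathrm{cyclic}}c_3^{-1}(|x_1|-|x_2|)^2\geq0$.

\smallskip
The remaining blocks are indexed by pairs $(i,k)$ with $i\leq n$ and $k\leq N$. For each pair put $d=\nabla_iX^k_i$ and $\eta=c_kc_i^2u^k_{ii}$, and let $Q$ be the block of $\cP$. The sums of $d$ and $\eta$ over $i$ are $\divv_gX^k$ and $H^k$. By Cauchy--Schwarz, it suffices to show that $Q$ dominates its block of $|\II|^2$, and that
\begin{equation}\label{eq:block}
 \eta^2\leq c_i^2Q,\qquad(\eta-td)^2\leq0.19\,Q,\qquad\text{where }t=\tfrac25.
\end{equation}

\emph{The case $i=k$.} Here $d=\eta=c_k^3u^k_{kk}$ and $Q=(1+c_k^{-2})\eta^2$, and the block of $|\II|^2$ is $\eta^2$. All three assertions follow.

\smallskip
\emph{The case $i\neq k$.} Write $c=c_i$ and $\gamma=c_k$. Put $\xi=c\gamma u^i_{ik}$ if $k\leq n$, and $\xi=0$ otherwise. The block of $|\II|^2$ is $\eta^2+2c^2\xi^2$, and
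\begin{align*}
 Q&=\bigl(d^2+2\nabla_iX^i_k\nabla_kX^i_i\bigr)+\bigl(\eta^2+2c^2\xi^2\bigr)+\bigl(s_i^2\xi^2+2s_is_k\gamma^{-1}\xi\eta\bigr)\\
 &=d^2+\eta^2+\frac{2s_is_k}{c+\gamma}\xi\eta+A\xi^2,
 \qquad A=1+c^2+\frac{2c^2(1+c\gamma)}{\gamma(c+\gamma)}\geq1+3c^2.
\end{align*}
By \eqref{eq:dX}, $\eta=pd+r\xi$, where
\[
 p=\frac{c(c+\gamma)}{1+c\gamma}\in[c^2,c],\qquad r=\frac{cs_is_k}{1+c\gamma},\qquad p^2+r^2=c^2.
\]
With $d'=d+r\xi$, we obtain
\[
 Q=d'^2+\eta^2+A'\xi^2,\qquad A'=A+(2/p-1)r^2,\qquad\eta=pd'+(1-p)r\xi.
\]
Hence $Q\geq\eta^2+2c^2\xi^2$ and $\eta^2\leq c^2Q$. Since $c^2\leq p$, we have $r^2/(1+3c^2)\leq p(1-p)/(1+3p)$, and therefore $r^2\leq\frac13p(1-p)A'$. Now
\[
 \eta-td=\frac{p-t}{1+p^2}(d'+p\eta)+\nu r\xi,\qquad\nu=t+\frac{(1-p)(1+pt)}{1+p^2},
\]
and Cauchy--Schwarz gives
\[
 (\eta-td)^2\leq\left(\frac{(p-t)^2}{1+p^2}+\frac{\nu^2}3p(1-p)\right)Q.
\]
If $p\leq t$, then $\nu\leq1.4$, and the factor is at most $(p-t)^2+\frac23p(1-p)\leq0.16$. If $p\geq t$, then $\nu\leq1$ and $(p-t)/(1+p^2)\leq0.3$, and the factor is at most $0.3(p-t)+\frac13p(1-p)<0.19$. This proves \eqref{eq:block}.
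\end{proof}

\subsection{Proof of Theorem~\ref{thm:jacobian}}

Let $B(y)=(r_0^2-|y|^2)^{-1}$ for $|y|<r_0$. This function is convex, and the operator norm of its Hessian satisfies $\|B''\|\leq C(1+|\nabla B|^{3/2})$, independently of $N$. So
\[
 E(s):=\sup_y\bigl(2\sqrt n\,s\|B''(y)\|-|\nabla B(y)|^2\bigr)
\]
is finite, convex and nondecreasing. For a large constant $K$, take $u=KF$ above and consider the system
\begin{equation}\label{eq:system}
 \divv X=h,\qquad h:=\Lambda y+\nabla B(y),\quad y:=F-\Phi.
\end{equation}
It is the Euler--Lagrange system of
\[
 \int_M\Bigl(K^{-1}\tr(1+K^2dF^{\mathsf T}dF)^{1/2}+\tfrac\Lambda2|y|^2+B(y)\Bigr)d\mu.
\]
By \eqref{eq:dX}, the integrand has positive definite Hessian in $(F,dF)$. Thus the linearization of \eqref{eq:system} is strongly elliptic, self-adjoint and invertible. We use the continuity method, replacing $\Phi$ by $t\Phi$ with $0\leq t\leq1$. At $t=0$ the solution is $F=0$. Since \eqref{eq:Theta} holds for every $t\Phi$, the estimates below are uniform in $t$, and we omit $t$. In Steps 1 and 2 the constants do not depend on $K$.

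\medskip
\emph{Step 1: the forcing term.} For $p\geq4$, the map $y\mapsto|h|^{p-2}h$ is the gradient of a radial convex function. Its derivative $V'$ is nonnegative, so $\langle X,V'dF\rangle\geq0$. Testing \eqref{eq:system} with $|h|^{p-2}h$, we get
\[
 \int_M|h|^pd\mu\leq\int_M\langle X,V'd\Phi\rangle d\mu\leq C_p\int_M|h|^{p-2}(1+|h|^{3/2})d\mu.
\]
Hence $\|h\|_{L^p}\leq C_p$ for every $p$. Let $L=1+\max|dF|$ and $\delta=\min(r_0-|y|)$. On a ball of radius $c\delta/L$ we have $1+|h|\geq c\delta^{-2}$, so $\delta^{n-2p}\leq C_pL^n$. Consequently,
\begin{equation}\label{eq:hbound}
 \max|h|\leq C_\varepsilon(1+\max|dF|)^\varepsilon\qquad\text{for every }\varepsilon>0.
\end{equation}

\emph{Step 2: the maximum principle.} We claim that $e^w<(K\Theta)^n$ if $K$ is large. Otherwise, $m:=\max e^w(K\Theta)^{-n}\geq1$. At a point $x$ where the maximum is attained, $|\nabla w|\leq C$ and $\nabla^2w\leq Cg$. Put $\tau=K^{-1}\tr a^{-1/2}(x)$. The arithmetic-geometric mean inequality gives $\tau\geq n\Theta(x)$, and $\langle X,dF\rangle\geq\tau-n/K$ at $x$. Since $\langle X,B''dF\rangle\geq0$ and $|h|\geq|\nabla B|$,
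\[
 |h|^2+2\langle X,\nabla h\rangle\geq2\Lambda\bigl(\langle X,dF\rangle-\sqrt n|d\Phi|\bigr)-E(|d\Phi|).
\]
Lemma~\ref{lem:identity} therefore gives, at $x$,
\begin{equation}\label{eq:max}
 2\Lambda\Bigl(\tau-\frac nK-\sqrt n|d\Phi|\Bigr)+S-E(|d\Phi|)+\cP-|H|^2\leq C(\tr a+|H|).
\end{equation}
Let $a_0>0$ be a small constant, and distinguish two cases.

Suppose that $\tr a(x)\leq a_0$. Lemma~\ref{lem:algebra}(2) gives $\cP-|H|^2-C|H|\geq-Ca_0$. Then \eqref{eq:max} and $\tau\geq n\Theta$ contradict \eqref{eq:Theta}, provided that $a_0$ is small and $K$ is large. Fix such an $a_0$.

Suppose that $\tr a(x)>a_0$. Then one eigenvalue of $a^{-1/2}(x)$ is bounded, so $e^{w(x)}\leq C(K\tau)^{n-1}$. This gives $mK\leq C\tau^{n-1}$. Everywhere on $M$ we have $K|dF|\leq Ce^w\leq CmK^n$, so $\max|dF|\leq C\tau^{(n-1)^2}$. By \eqref{eq:max}, Lemma~\ref{lem:algebra}(3) and \eqref{eq:hbound},
\[
 \tau\leq C(1+\max|h|^2)\leq C(1+\tau^{1/2}).
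\]
Thus $\tau\leq C$, which contradicts $K\leq C\tau^{n-1}$ for large $K$. The claim follows.

\medskip
\emph{Step 3: higher regularity.} Fix $K$ as in Step 2. Then $du$ is bounded, and by \eqref{eq:hbound} so are $(r_0-|y|)^{-1}$, $h$ and $\nabla h$. In particular, $a$ is uniformly elliptic. By Lemmas~\ref{lem:identity} and \ref{lem:algebra}, for a large constant $A$ the bounded function $W=e^{Aw}$ satisfies
\[
 \divv_g(a\nabla W)\geq c|\nabla^2u|^2-C.
\]
Integrate this against the Dirichlet Green function of $\divv_g(a\nabla\,\cdot\,)$ on a ball of fixed size, with pole at the center $x$. By \cite{LSW}, this function is at most $Cd(x,\cdot)^{2-n}$, and it is at least $cd(x,\cdot)^{2-n}$ on the half ball. It follows that
\[
 \sum_{r=2^{-j}\leq r_1}r^{2-n}\int_{B_r(x)}|\nabla^2u|^2dv_g\leq C
\]
for a fixed $r_1>0$. Hence, given $\varepsilon_0>0$, there is a radius $r\in[c(\varepsilon_0),\varepsilon_0]$ at which the summand is at most $\varepsilon_0$. By the Poincar\'e inequality, $du$ has small mean square oscillation on $B_r(x)$. The derivatives of $u$ solve the differentiated system, a strongly elliptic quasilinear system in divergence form with bounded, uniformly continuous coefficients and bounded data. The $\varepsilon$-regularity theorem of Giusti--Miranda and Morrey (see \cite[Chapters~IV and VI]{Giaquinta}) now gives a uniform $C^{1,\alpha}$ bound for $u$ near $x$. Schauder theory bounds all higher derivatives.

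Thus \eqref{eq:system} has a smooth solution, and $\Jac F\leq K^{-n}e^w<\Theta^n$. \qed

\section{Gradient estimates along minimizing sequences}\label{sec:gradient}

\subsection{Minimizing sequences and the Bochner inequality}

Fix $(M,g_0)$. A \emph{minimizing sequence} is a sequence of smooth metrics $g_i\geq g_0$ with
\[
 \delta_i:=J(g_i)-\inf_{g\geq g_0}J(g)\longrightarrow0.
\]
We work with sequences of functions and usually suppress the index $i$. Thus $g=g_i$, $\mu=\mu_{g_i}$, $J=J(g_i)$, all integrals are over $M$ with respect to $\mu$ unless indicated otherwise, and $o(1)$ refers to $i\to\infty$.

We say that $A\leq B$ \emph{asymptotically} if $\mu\{A>B+t\}\to0$ for every $t>0$. We write $A\approx B$ if $|A-B|\leq0$ asymptotically. A sequence of smooth functions is \emph{tame} if the functions and their gradients are uniformly bounded. A sequence of Lipschitz functions is \emph{regular} if the functions are uniformly bounded and their gradients are uniformly integrable.

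Put $\lambda=8\kappa$. For tame $f$ and $F$, we write $F=\cR f$ if
\begin{equation}\label{eq:resolvent}
 \int\bigl(\langle\nabla F,\nabla z\rangle+\lambda(F-f)z\bigr)=o(1)\qquad\text{for every regular }z.
\end{equation}
This relation is linear, and $1=\cR1$. If $F=\cR f$, $F'=\cR f'$ and $f\approx f'$, then testing with $F-F'$ shows that
\begin{equation}\label{eq:unique}
 F\approx F'\qquad\text{and}\qquad\nabla F\approx\nabla F'.
\end{equation}

A \emph{refinement} of $(g_i)$ is a minimizing sequence $g_i'\geq g_i$ such that $g'\approx g$, the total variation of $\mu_{g'}-\mu_g$ tends to zero, and every relation $F=\cR f$ valid for $(g_i)$ remains valid for $(g_i')$. Tame sequences remain tame after refinement. Asymptotic inequalities between functions and their gradients mean the same for both sequences. We shall pass to a refinement only finitely many times.

The next proposition is our substitute for a lower Ricci bound.

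\begin{proposition}\label{prop:bochner}
Let $f$ be tame and bounded below by a positive constant. Let $\vartheta$ be a smooth function on $(0,\infty)$ with $\vartheta'>0$, and let $\psi(\ell,q)\geq0$ be smooth and nondecreasing in $q\geq0$. Then there are smooth functions $F$ with $\min f\leq F\leq\max f$, and Lipschitz functions $0\leq\zeta\leq1$, with the following properties.
\begin{enumerate}
\item For some refinement, $F$ is tame and $F=\cR f$.
\item For the original sequence, $\zeta\approx1$ and $\int|\nabla\zeta|=o(1)$. Near the support of $\zeta$, $|\nabla F|$ is uniformly bounded and $\Delta F=\lambda(F-f)$.
\item Put $\ell=\vartheta(F)$, $q=|\nabla\ell|^2$ and $\psi=\psi(\ell,q)$. Then $\int\zeta\,\cT\leq o(1)$, where
\[
 \cT:=\psi|\nabla^2\ell|^2+\tfrac12\langle\nabla\psi,\nabla q\rangle+\psi\langle\nabla\ell,\nabla\Delta\ell\rangle-\kappa\psi q.
\]
\end{enumerate}
\end{proposition}

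\begin{proof}
Fix a small absolute constant $\varepsilon>0$ and a constant $L$ which is large compared with the bounds for $f$ and $|\nabla f|$. Put $\sigma_0=\varepsilon/L$.

\medskip
\emph{Step 1: the equation.} Choose a smooth function $\rho(s)$ with $\rho=1$ for $s\leq4L$, $\rho=(1+\sigma_0^2s^2)^{-1/2}$ for $s\geq5L$, and $|\rho-1|+|s\rho'|\leq C\varepsilon^2$ on $[0,6L]$. Then $(s\rho)'>0$. Writing $s=|\nabla F|$, we solve the elliptic equation
\[
 \divv Y=h,\qquad Y:=\rho(s)\nabla F,\qquad h:=\lambda(F-f).
\]
The maximum principle gives $\min f\leq F\leq\max f$. At a maximum point of $s$, differentiating the equation gives
\[
 \lambda(s^2-s|\nabla f|)\leq-\rho(s)\,(\Ric_g+\nabla^2\phi)(\nabla F,\nabla F).
\]
Since $\rho(s)\to0$ as $s\to\infty$, this bounds $s$ for each fixed $i$. The continuity method gives a smooth solution (see \cite[Chapters~13 and 17]{GT}).

\medskip
\emph{Step 2: stretching where the gradient is large.} Choose a smooth nondecreasing function $\sigma(s)$, equal to $0$ for $s\leq L$ and to $\sigma_0$ for $s\geq2L$, with $\sigma'\leq2\sigma_0/L$. Choose a cutoff $\chi(s)$, equal to $1$ for $s\leq2L$ and to $0$ for $s\geq3L$, with $|\chi'|\leq2/L$. Set
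\[
 b_0=\sigma^2Y\otimes Y,\qquad Z_0=\bigl(\chi\sigma^2h+\langle\nabla\sigma^2,\nabla F\rangle\bigr)\nabla F.
\]
Where $\sigma\neq0$, we have $\langle\nabla F,\nabla h\rangle\geq\lambda s^2/2=4\kappa s^2$, and $|h|$ is small compared with $s$. We claim that, on $\{s\leq6L\}$,
\begin{equation}\label{eq:b0}
 \cB(b_0)-\divv Z_0\geq\sigma^2\bigl(\tfrac12|\nabla^2F|^2+3\kappa s^2\bigr).
\end{equation}
Indeed, on $\{s<4L\}$, formula \eqref{eq:B2} shows that the left side equals
\[
 \sigma^2|\nabla^2F|^2+\tfrac12\langle\nabla\sigma^2,\nabla s^2\rangle+\sigma^2\langle\nabla F,\nabla h\rangle+\divv\bigl((1-\chi)\sigma_0^2h\nabla F\bigr).
\]
The second term is nonnegative, and the last is at least $-C\sigma^2|h||\nabla^2F|$. On $\{3L<s\leq6L\}$, formula \eqref{eq:B1} shows that the left side equals $\sigma_0^2(h^2+2Y(h)+\tr(\nabla Y)^2)$, and $|\nabla Y-\nabla^2F|\leq C\varepsilon^2|\nabla^2F|$. This proves \eqref{eq:b0}. On $\{s\leq6L\}$ we also have, with an absolute constant $C$,
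\begin{equation}\label{eq:b0errors}
 \tr b_0\leq(1+C\varepsilon^2)\sigma^2s^2\leq C\varepsilon^2,\qquad|\nabla b_0|+|Z_0|\leq C\varepsilon\sigma(|\nabla^2F|+s).
\end{equation}

On $\{s>5L\}$, the tensor $g^{-1}-b_0$ is the inverse of the graph metric $g+\sigma_0^2dF\otimes dF$, whose relative volume density is $W=(1+\sigma_0^2s^2)^{1/2}$. By Proposition~\ref{prop:stretch}(2), the left side of \eqref{eq:gain} for this metric is at least
\begin{equation}\label{eq:graphzone}
 \lambda(W-W^{-1})-2\kappa\log W\geq(2\lambda-2\kappa)\log W\geq c>0.
\end{equation}

\emph{Step 3: the test deformation.} From now on, constants may depend on $L$, $\psi$, $\vartheta$ and the bounds for $f$, but not on $i$. Choose $\tau=\tau_i\to0$ with $\tau_i>0$ and $\delta_i=o(\tau_i)$, and set
\[
 b_1=\chi\psi\,d\ell\otimes d\ell,\qquad Z_1=\divv(\chi\psi\nabla\ell)\nabla\ell,\qquad(g')^{-1}=g^{-1}-b_0-\tau b_1.
\]
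On compact sets, a nonnegative smooth function dominates a multiple of the square of its gradient. We apply this to $\psi$ as a function of $(\ell,\nabla\ell)$. Together with $\psi_q\geq0$ and $|\nabla\Delta\ell|\leq C(1+|\nabla^2\ell|)$, it gives, on $\{s<2L\}$,
\[
 \cT\geq\tfrac12\psi|\nabla^2\ell|^2-C,\qquad|\nabla b_1|^2+|Z_1|^2\leq C(1+\psi|\nabla^2\ell|^2).
\]
On the same set, $\cB(b_1)-\divv Z_1-\kappa\tr b_1=\cT$ by \eqref{eq:B2}. On $\{2L\leq s\leq3L\}$, all these quantities are $O(1+|\nabla^2F|^2)$. After multiplication by $\tau$, they are absorbed there by the right side of \eqref{eq:b0}.

Put $G_0=\sigma^2(|\nabla^2F|^2+s^2)$ on $\{s\leq6L\}$, and $G_0=1$ elsewhere. For small $b=b_0+\tau b_1$ we have $2\log(dv_{g'}/dv_g)\leq\tr b+C(\tr b)^2$. Proposition~\ref{prop:stretch}(1) and \eqref{eq:b0}--\eqref{eq:graphzone} now show that \eqref{eq:gain} holds for large $i$, with
\[
 Z=Z_0+\tau Z_1,\qquad G=cG_0+\tau(1-C\tau)\,\cT\,\mathbf 1_{\{s<2L\}}-C'\tau^2.
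\]
Write $\mu_{g'}=v^2\mu$. Since $J(g)-J(g')\leq\delta_i$ and $\cT\geq-C$ on $\{s<2L\}$, Proposition~\ref{prop:comparison} gives
\begin{equation}\label{eq:v}
 \int\bigl(G_0v^2+|dv|^2_{g'}+(v-1)^2\bigr)=o(1),\qquad\int_{\{s<2L\}}\cT v^2\leq o(1).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:v}, $\mu_{g'}-\mu$ tends to zero, so $(g'_i)$ is minimizing. Moreover $G_0\approx0$, so $g'\approx g$ and $\mu\{s\geq2L\}\to0$. Put $\zeta=\chi(s)\min(v^2,1)$. On $\{2L\leq s\leq3L\}$ we have $|\nabla\chi|+|\cT|\leq CG_0$. Also $\zeta\leq v^2$ and $\int(v^2-\zeta)=o(1)$. Hence \eqref{eq:v} implies (2) and (3).

For (1), note that $|dF|_{g'}\leq1/\sigma_0$, so $F$ is tame for $(g_i')$. Let $z$ be regular for $(g_i')$. We have $\zeta\mu\leq\mu_{g'}$, and $g'\leq2g$ on the support of $\zeta$. Thus $\zeta z$ is regular for $(g_i)$. If $F_0$ is either $F$ or a tame sequence for $(g_i)$, uniform integrability gives
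\[
 \int\langle dF_0,d(\zeta z)\rangle_g\,d\mu=\int\langle dF_0,dz\rangle_{g'}\,d\mu_{g'}+o(1).
\]
So every relation \eqref{eq:resolvent} passes to $(g_i')$. Testing $\divv Y=h$ with $\zeta z$ shows in the same way that $F=\cR f$ for $(g'_i)$.
\end{proof}

\subsection{The sharp gradient estimate}

Let $u_1^0,\dots,u_N^0$ be smooth positive functions on $M$ with sum $1$. For a nonempty subset $A\subset\{1,\dots,N\}$, a subscript $A$ denotes summation over $j\in A$. Suppose that
\begin{equation}\label{eq:initial}
 |\nabla(u^0_A)^{1/10}|_{g_0}\leq B_0\quad\text{for every }A,\qquad B_0\geq1.
\end{equation}

\begin{proposition}\label{prop:sharp}
There is $m_0=m_0(n,B_0)$ such that, for each $m\geq m_0$, there are a minimizing sequence and tame functions $u_1,\dots,u_N$, bounded below by a positive constant, with $\sum u_j\approx1$ and the following properties. Put $I=\sum u_j|\nabla\log u_j|^2$. Then
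\begin{enumerate}
\item $I\leq C$ asymptotically;
\item $\sum_j\int(u_j-u_j^0)d_j\leq CmB_0J+o(1)$ for any functions $d_j$ which are $1$-Lipschitz for $g_0$;
\item $\displaystyle\int I^{n/2}\leq\kappa^nJ+\frac{CJ}{\sqrt m}+C\left(J\int\min(|\phi|,1)\right)^{1/2}+o(1)$.
\end{enumerate}
The constant $C$ depends only on $n$.
\end{proposition}

\begin{proof}
By finitely many applications of Proposition~\ref{prop:bochner}(1), we find a minimizing sequence and tame functions $u_j^{k+1}=\cR u_j^k$ for $0\leq k<2m$. By linearity and \eqref{eq:unique}, $\sum_ju_j^k\approx1$. Define
\[
 u_j=\frac1m\sum_{k=m+1}^{2m}u_j^k.
\]

\emph{Step 1: a rough estimate.} Define $B_{k+1}>0$ as the unique root of
\[
 9B_{k+1}^2-\kappa+\frac\lambda{10}\bigl(1-(B_k/B_{k+1})^{10}\bigr)=0.
\]
These numbers decrease to $\sqrt\kappa/3<1$. Choose $m_0$ with $B_{m_0}\leq1$. We claim that $|\nabla(u^k_A)^{1/10}|\leq B_k$ asymptotically, for every $A$.

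Assume this for $k$. Apply Proposition~\ref{prop:bochner} with $f=u_A^k$, $\ell=F^{1/10}$ and $\psi=\ell^{18}\chi(q)$, where $\chi$ is nondecreasing and vanishes exactly for $q\leq B_{k+1}^2$. On the support of $\zeta$,
\[
 \Delta\ell=-\frac{9q}\ell+\frac\lambda{10}(1-r^{10})\ell,\qquad r:=f^{1/10}/\ell.
\]
The terms of $\cT$ containing $\langle\nabla\ell,\nabla q\rangle$ cancel. By Young's inequality,
\begin{align*}
 \cT&\geq\psi q\left(\frac{9q}{\ell^2}-\kappa+\frac\lambda{10}\Bigl(1+9r^{10}-10r^9\frac{|\nabla f^{1/10}|}{\sqrt q}\Bigr)\right)\\
 &\geq\psi q\left(\frac{9q}{\ell^2}-\kappa+\frac\lambda{10}\Bigl(1-\frac{|\nabla f^{1/10}|^{10}}{q^5}\Bigr)\right).
\end{align*}
By \eqref{eq:unique}, $F\approx u_A^{k+1}$ together with gradients. In particular, $\ell\leq1$ asymptotically. The last expression is uniformly bounded on the support of $\zeta$. Asymptotically it is at least $\psi q\bigl(9q-\kappa+\frac\lambda{10}(1-B_k^{10}q^{-5})\bigr)$, which is zero for $q\leq B_{k+1}^2$ and positive otherwise. Since $\int\zeta\cT\leq o(1)$, we get $q\leq B_{k+1}^2$ asymptotically. The claim follows.

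Suppose that, at a point, a positive probability vector $p$ satisfies $|\nabla p_A^{1/10}|\leq B$ for every $A$. Given a unit vector $e$ and $t>0$, take $A=\{j:e(\log p_j)>t\}$. Then $tp_A\leq10Bp_A^{9/10}$, so $p_A\leq(10B/t)^{10}$. It follows that
\begin{equation}\label{eq:moments}
 \sum\nolimits_jp_j|\nabla\log p_j|^l\leq CB^l,\qquad1\leq l\leq8.
\end{equation}
Asymptotically, \eqref{eq:moments} holds for $(u_j^k)$ with $B=B_0$, and with $B=1$ if $k\geq m$. It also holds for $(u_j)$ with $B=1$, by the concavity of $t^{9/10}$. This proves (1). Testing \eqref{eq:resolvent} with $d_j$, we get
\[
 \sum_j\int(u_j^{k+1}-u_j^k)d_j\leq\frac1\lambda\sum_j\int|\nabla u_j^{k+1}|+o(1)\leq CB_0J+o(1),
\]
which proves (2).

\medskip
\emph{Step 2: the gradient of the weight.} Let $\omega\geq0$ be smooth and nonincreasing, constant on $(-\infty,-2]$ and zero on $[2,\infty)$, with $\omega'\leq-1$ on $[-1,1]$. Take $(g')^{-1}=(1-\tau\omega(\phi))g^{-1}$, where $\tau\to0$ and $\delta_i=o(\tau)$. By \eqref{eq:B0} and \eqref{eq:optimal},
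\[
 \cB(\omega g)-n\kappa\omega=\Delta\omega+|\omega'||\nabla\phi|^2-2\kappa\omega\phi.
\]
So \eqref{eq:gain} holds with $Z=\tau\nabla\omega$ and $G=\tau\bigl(\frac12|\omega'||\nabla\phi|^2-C\min(|\phi|,1)\bigr)-C\tau^2$. Proposition~\ref{prop:comparison} gives a function $v$ with $\int(|\nabla v|^2+(v-1)^2)=o(1)$ and
\[
 \int_{\{|\phi|\leq1\}}v^2|\nabla\phi|^2\leq C\int\min(|\phi|,1)+o(1).
\]
Put $\theta=\min(v^2,1)(1-|\phi|)_+$ and $\mathcal E=1-\theta+2\theta|\nabla\phi|+|\nabla\theta|$. Then $\mathcal E$ is uniformly integrable, and
\begin{equation}\label{eq:theta}
 \int\mathcal E\leq C\left(J\int\min(|\phi|,1)\right)^{1/2}+o(1).
\end{equation}

\emph{Step 3: the sharp constant.} Fix $j$. Apply Proposition~\ref{prop:bochner} with $f=\frac1m\sum_{k=m}^{2m-1}u_j^k$, $\ell=\log F$ and $\psi=e^\ell q$. Put $h=\lambda(F-f)$. By \eqref{eq:unique},
\[
 F\approx u_j,\qquad h\approx\frac\lambda m(u_j^{2m}-u_j^m),
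\]
and the same holds for the gradients. On the support of $\zeta$ we have $\Delta\ell=h/F-q$, so
\[
 \cT=Fq|\nabla^2\ell|^2+\tfrac12F|\nabla q|^2-\tfrac14\langle\nabla F,\nabla q^2\rangle+q\langle\nabla\ell,\nabla h\rangle-q^2h-\kappa Fq^2.
\]
Expand $|\nabla^2\ell+(qg-d\ell\otimes d\ell)/\kappa|^2\geq0$, and use $\Delta_g\ell=\Delta\ell+\langle\nabla\phi,\nabla\ell\rangle$. This gives
\[
 \kappa Fq|\nabla^2\ell|^2\geq\theta\Bigl(Fq^3+\tfrac12\langle\nabla F,\nabla q^2\rangle-2q^2h-2q^2\langle\nabla F,\nabla\phi\rangle\Bigr).
\]
We insert this in $\int\zeta\cT\leq o(1)$ and integrate the terms containing $\nabla q^2$ by parts. The derivatives of $\zeta$ contribute $o(1)$. With $\beta=\frac34\kappa+\frac52\theta\in[1,6]$, we obtain
\begin{equation}\label{eq:yau}
 \int\zeta Fq^3\leq\int\zeta\Bigl(\kappa^2Fq^2+F(q^{5/2}+q^3)\mathcal E+\beta q^2h+\kappa q^{3/2}|\nabla h|\Bigr)+o(1).
\end{equation}
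Apart from the factor $\mathcal E$, all integrands are uniformly bounded. We may therefore replace $\zeta$ by $1$, $F$ by $u_j$, and $q$ by $q_j:=|\nabla\log u_j|^2$. In the last two terms, the negative contribution of $u_j^m$ to $\beta q^2h$ absorbs the term $q_j^2u_j^m$ arising from Young's inequality. Thus these two terms are asymptotically at most
\[
 \frac Cm\Bigl(q_j^2u_j^{2m}+u_j^{2m}|\nabla\log u_j^{2m}|^4+u_j^m|\nabla\log u_j^m|^4\Bigr).
\]
Since $u_j^{2m}\leq mu_j$, we have $\sum q_j^2u_j^{2m}\leq(m\sum u_jq_j^4)^{1/2}\leq C\sqrt m$ asymptotically. Summing \eqref{eq:yau} over $j$ and using \eqref{eq:moments}, we get
\[
 \int\sum u_jq_j^3\leq\kappa^2\int\sum u_jq_j^2+C\int\mathcal E+\frac{CJ}{\sqrt m}+o(1).
\]
Since $\kappa^2q^2\leq\frac23q^3+\frac13\kappa^6$, the first term on the right may be replaced by $\kappa^6J$, at the price of tripling the others. Finally, by Jensen's inequality, asymptotically
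\[
 I^{n/2}\leq\Bigl(\sum u_jq_j^3\Bigr)^{n/6}\leq\kappa^n\Bigl(1-\frac n6+\frac n{6\kappa^6}\sum u_jq_j^3\Bigr).
\]
Together with \eqref{eq:theta}, this proves (3).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Construction of the equivariant map}

Let $\cV_\infty$ be the infimum of $\cV(M')/D$ over all connected covers $M'\to M$ of finite degree $D$, and put $c_n=(\kappa^2/4n)^{n/2}$.

\begin{proposition}\label{prop:map}
Suppose that $\pi_1(M)$ is residually finite, and let $0<\varepsilon<1$. Then there are a connected cover $M'\to M$ of finite degree $D$, a free $\pi_1(M')$-set $\mathcal L$ with finitely many orbits, and a smooth equivariant map $\Psi$ from $\widetilde M$ to the unit sphere of $\ell^2(\mathcal L)$, with compactly supported coordinates, such that
\[
 \int_{M'}\Jac\Psi\leq(c_n\cV_\infty+C\varepsilon)D.
\]
Here $C$ depends only on $n$ and $\cV_\infty$.
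\end{proposition}

\begin{proof}
\emph{Step 1: the choice of constants.} Let $E$ be the function in Theorem~\ref{thm:jacobian} for $r_0=\varepsilon/4$, and define
\[
 \Xi(s,\phi)=e^\phi\left(\frac s{\sqrt n}+\frac{E(s)+n\kappa-2\kappa\phi}{2n\Lambda}\right)_+^n.
\]
For $s$ in a bounded interval, $\Xi$ vanishes for large $\phi$ and decays exponentially as $\phi\to-\infty$. Hence it is bounded, and it is uniformly Lipschitz in $\phi$. Let $C_0$ be the dimensional constant in \eqref{eq:dPhi} below. We fix $\Lambda$, and then $C_1$, so large that
\begin{equation}\label{eq:Xi}
 \Xi(s,\phi)\leq n^{-n/2}s^n+\varepsilon+C_1\min(|\phi|,1)\qquad\text{for }s\leq C_0,\ \phi\in\R.
\end{equation}

Let $0<\delta<1/4$ be small, depending on $\varepsilon$ and $C_1$. Choose a finite cover $M_1\to M$ with a metric $g_0$ such that $\Sc_{g_0}\geq-n\kappa$ and the volume divided by the degree is at most $\cV_\infty+\delta$. On $M_1$, choose smooth functions $\beta_j\geq0$ with $\sum\beta_j^{10}=1$, supported in contractible balls of radius at most $1$.

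On any finite cover $M'\to M_1$, we lift $g_0$, and we denote the separate lifts of these functions by $\beta_1,\dots,\beta_N$. Let $x_j$ be the centers of the lifted balls, and let $d_j=d_{g_0}(x_j,\cdot)$. For small $\eta>0$, the functions $u_j^0=(1-N\eta)\beta_j^{10}+\eta$ satisfy $\sum u_j^0d_j\leq2$. They satisfy \eqref{eq:initial} with $B_0=1+\max(\sum|\nabla\beta_j|^2)^{1/2}$, which does not depend on $M'$.

Fix $m\geq\max(m_0,\delta^{-1})$, and then a large number $r$. By residual finiteness, we may choose $M'$ with no noncontractible loop of length less than $10r$. Let $D$ be its degree over $M$, and apply Proposition~\ref{prop:sharp} to $(M',g_0)$. Along the resulting minimizing sequence,
\[
 J\leq(\cV_\infty+\delta)D+o(1).
\]
By Proposition~\ref{prop:yamabe} and \eqref{eq:optimal},
\[
 \cV_\infty D\leq\int\Bigl(1-\frac{2\phi}n\Bigr)_+^{n/2}e^\phi\,d\mu\leq J-c\int\min(\phi^2,1)\,d\mu.
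\]
Consequently, using Proposition~\ref{prop:sharp}(3),
\begin{equation}\label{eq:small}
\begin{split}
 \int\min(|\phi|,1)\,d\mu&\leq C\delta^{1/2}D+o(1),\\
 \int I^{n/2}d\mu&\leq(\kappa^n\cV_\infty+C\delta^{1/4})D+o(1).
\end{split}
\end{equation}

\emph{Step 2: localization.} Let $\Omega$ be the set where $\sum_ju_j\mathbf 1_{\{d_j>r/2\}}>\delta$. By Proposition~\ref{prop:sharp}(2),
\begin{equation}\label{eq:Omega}
 \mu(\Omega)\leq\frac{CmB_0}{\delta r}D+o(1).
\end{equation}
Choose smooth cutoffs $0\leq\chi_j\leq1$, equal to $1$ on $\{d_j\leq r/2\}$ and supported in $\{d_j<r\}$, with $|\nabla\chi_j|_{g_0}\leq3/r$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Set $\Phi_1=(\chi_j\sqrt{u_j})_j$, and let $\Phi\colon M'\to\R^{2N}$ be the unit vector in the direction of
\[
 \Bigl(\Phi_1,\ \bigl(1-\chi(|\Phi_1|^2)\bigr)(\beta_j^5)_j\Bigr).
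\]
This vector has length at least $\frac12$, so $\Phi$ is tame. Since $g\geq g_0$, we have $|d\Phi_1|\leq\frac12\sqrt I+3/r$ asymptotically, and hence $|d\Phi|\leq CB_0$ asymptotically. Outside $\Omega$ we have $|\Phi_1|^2\geq1-\delta$ asymptotically, and therefore
\begin{equation}\label{eq:dPhi}
 |d\Phi|\leq(1-\delta)^{-1/2}\Bigl(\tfrac12\sqrt I+3/r\Bigr)\leq C_0
\end{equation}
asymptotically. Here $C_0$ depends only on $n$, by Proposition~\ref{prop:sharp}(1).

The function $\Xi(|d\Phi|,\phi)$ is bounded along the sequence, so sets whose measure tends to zero do not contribute to its integral. On $\Omega$ it is asymptotically bounded by a constant independent of $r$ and $M'$. We now combine \eqref{eq:Xi}--\eqref{eq:dPhi}. If $\delta$ is small and then $r$ is large, a sufficiently late member of the minimizing sequence satisfies
\[
 \int_{M'}\Xi(|d\Phi|,\phi)\,d\mu<(c_n\cV_\infty+C\varepsilon)D.
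\]
Fix this member. By \eqref{eq:optimal}, the integral is that of the $n$-th power of the right side of \eqref{eq:Theta} against $dv_g$. Theorem~\ref{thm:jacobian} therefore gives a smooth map $F\colon M'\to\R^{2N}$ with
\begin{equation}\label{eq:F}
 |F-\Phi|<r_0,\qquad\int_{M'}\Jac F\,dv_g<(c_n\cV_\infty+C\varepsilon)D.
\end{equation}

\emph{Step 3: lifting.} We cut off the coordinates of $F$ by functions of $F$ itself, so that the Jacobian bound is retained. Each label $\alpha\in\{1,\dots,2N\}$ has a center $x_\alpha$, and $\Phi_\alpha$ is supported in the $g_0$-ball $B_r(x_\alpha)$. Define $\Upsilon\colon\R^{2N}\to\R^{2N}$ by
\[
 \Upsilon(y)_\alpha=y_\alpha\,\chi\Biggl(\sum_{d_{g_0}(x_\alpha,x_{\alpha'})\leq2r}y_{\alpha'}^2\Biggr).
\]
Let $y=F(x)$. If $\Phi_\alpha(x)\neq0$, the sum contains every label in the support of $\Phi(x)$, so it exceeds $(1-r_0)^2>\frac12$. If $d_{g_0}(x,x_\alpha)>3r$, the sum contains none of these labels, so it is less than $r_0^2<\frac14$. Thus $\Upsilon(F)_\alpha$ vanishes outside $\overline{B_{3r}(x_\alpha)}$. Moreover, near $y$ the map $\Upsilon$ changes only the coordinates outside the support of $\Phi(x)$, whose total length is less than $r_0$. It follows that $|\Upsilon(y)|\geq1-r_0$ and $\|d\Upsilon_y\|\leq1+Cr_0$. Hence
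\[
 \Jac\frac{\Upsilon(F)}{|\Upsilon(F)|}\leq(1+C\varepsilon)\Jac F.
\]
Each ball $B_{4r}(x_\alpha)$ is evenly covered by $\widetilde M$. Let $\mathcal L$ be the set of pairs consisting of a label $\alpha$ and a sheet over its ball. Lifting the $\alpha$-th coordinate of $\Upsilon(F)/|\Upsilon(F)|$ separately to each sheet defines $\Psi$. The required bound follows from \eqref{eq:F}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The representation $\ell^2(\mathcal L)$ embeds isometrically and equivariantly in $L^2(\widetilde M)$, by means of normalized indicator functions of disjoint sets. Letting $\varepsilon\to0$ in Proposition~\ref{prop:map}, we obtain
\begin{equation}\label{eq:final}
 \SV_\infty(M)\leq c_n\cV_\infty\leq c_n\cV(M)\leq c_n\Vol(M,g).
\end{equation}

Suppose that equality holds. Then $\Vol(M,g)=\cV(M)>0$, so every conformal class on $M$ has negative Yamabe constant. By the maximum principle, the metric in $[g]$ with scalar curvature $-n\kappa$ is at most $g$. By the minimality of the volume, it equals $g$. Thus $g$ is a negative Yamabe metric which attains $\sigma(M)$, and such a metric is Einstein (see \cite[Section~1]{Schoen}). So $\Ric_g=-(n-1)g$. By \eqref{eq:entropy},
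\[
 c_n\Vol(M,g)=\SV_\infty(M)\leq\SV(M)\leq\left(\frac{\Ent(g)^2}{4n}\right)^{n/2}\Vol(M,g),
\]
so $\Ent(g)\geq n-1$. By the theorem of Ledrappier--Wang \cite{LW}, a closed manifold with $\Ric\geq-(n-1)$ and volume entropy at least $n-1$ is hyperbolic. Conversely, if $g$ is hyperbolic, then $\SV(M')=c_n\Vol(M',g)$ for every finite cover $M'$, by \cite{BCG95}. \qed

\subsection{Proofs of the corollaries}

Corollary~\ref{cor:yamabe} follows from \eqref{eq:final} and Proposition~\ref{prop:yamabe} with $\mu=dv_g$.

For Corollary~\ref{cor:simplicial}, we use Gromov's smoothing argument. Let $M'$ and $\Psi$ be as in Proposition~\ref{prop:map}, and put $p_\alpha=\Psi_\alpha^2$. By duality with bounded cohomology (see \cite{Gromov82}, and \cite[Section~2.2]{OAI1} for this form), $\|M'\|$ is the supremum of
\[
 \int_{M'}\sum_{\alpha_0,\dots,\alpha_n}c(\alpha_0,\dots,\alpha_n)\,p_{\alpha_0}\,dp_{\alpha_1}\wedge\dots\wedge dp_{\alpha_n}
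\]
over invariant alternating cocycles $c$ on $\mathcal L^{n+1}$ with $|c|\leq1$. By Cauchy--Schwarz and the Cauchy--Binet formula, the integrand has norm at most
\[
 2^n\Biggl(\sum_{\alpha_1,\dots,\alpha_n}|d\Psi_{\alpha_1}\wedge\dots\wedge d\Psi_{\alpha_n}|^2\Biggr)^{1/2}=2^n\sqrt{n!}\,\Jac\Psi.
\]
Since $\|M'\|=D\|M\|$, letting $\varepsilon\to0$ gives $\|M\|\leq2^n\sqrt{n!}\,c_n\Vol(M,g)$. \qed

\end{document}
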